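# Sharp non-uniqueness for the periodic generalized KdV equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a real polynomial of degree at least four. We show that $u_t+u_{xxx}+\partial_xf(u)=0$ on the circle has a continuum of solutions from each of a dense set of initial data. The solutions lie in $C_tH^s_x$ and $C_tC^s_x$ for every $s<1/2$, solve the equation in the ordinary sense of distributions, and are limits of smooth solutions. The exponent $1/2$ is optimal. This disproves a conjecture of Gismondi, Ma, Pathak and Radu for every non-integrable power.

## 1. Introduction

We study real solutions of

$$u_t+u_{xxx}+\partial_xf(u)=0,\qquad x\in\mathbb T=\mathbb R/2\pi\mathbb Z,\tag{1}$$

where $f(u)=\sum_{p\le k}f_pu^p$ is a real polynomial of degree $k$.

### Previous results

- Colliander, Keel, Staffilani, Takaoka and Tao [4] proved local well-posedness in $H^s$ for $s\ge1/2$ (stated for small data for general $f$, and for all data in the quartic case). Below $1/2$ they showed that the solution map is not analytic. This does not exclude uniqueness or continuous dependence.
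- Molinet and Tanaka [10] proved unconditional uniqueness, that is, uniqueness in all of $L^\infty_tH^s_x$, for $s>1/2$.
- In the integrable cases, unconditional uniqueness persists below $1/2$. It holds in $L^2$ for KdV [1] and in $H^{1/3}$ for mKdV [9].
- Non-uniqueness was known only for generalized solutions whose nonlinearity is not in $C_tL^1_x$. After work of Christ [3], Gismondi, Ma, Pathak and Radu [6] constructed such solutions for $f=\pm u^k$, $k\ge3$, in $C_tH^s_x$ with $s<\frac12-\frac1k$. They conjectured unconditional well-posedness for all $s\ge\frac12-\frac1k$ [6, Conjecture 1.1].

### New results

Put $\langle n\rangle=\max(1,|n|)$ and $\|u\|_{A^s}=\sum_n\langle n\rangle^s|\hat u(n)|$. Then $A^s\subset H^s$, and $A^s\subset C^s$ for $0<s<1$.

**Theorem 1.** *Let $k\ge4$. There is a set $\mathcal W\subset\bigcap_{s<1/2}A^s$, dense in $A^s$ and in $H^s$ for every $s<1/2$, with the following property. For every $u_0\in\mathcal W$ and every sufficiently small $T>0$, equation (1) has a continuum of distributional solutions*

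$$u\in\bigcap_{s<1/2}C([0,T];A^s),\qquad u(0)=u_0.$$

*Each is a limit of smooth solutions of (1) in all these spaces. There is a frequency $n$ for which the functions $t\mapsto|\hat u(t,n)|$ are pairwise distinct.*

In particular these solutions are continuous, they conserve the mean and the $L^2$ norm, and no time-dependent translation identifies two of them.

**Corollary 2.** *Let $k\ge4$ and $0<s<1/2$.*

1. *Uniqueness fails in $C_tH^s_x$ and in $C_tC^s_x$. By [10], the threshold for uniqueness in both scales is exactly $1/2$.*
2. *The smooth solution map has no continuous extension $O\to C([0,T];\mathcal D')$, for any nonempty open $O\subset H^s$ and any $T>0$.*
3. *Conjecture 1.1 of [6] is false for every $k\ge4$ and both signs.*

The corollary is immediate from the theorem. We do not settle the case $k=3$ of the conjecture, or unconditional uniqueness at exactly $s=1/2$.

### Method

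We place groups of six waves on a smooth background, at rapidly increasing frequencies. Group $j$ sits at a hyperbolic relative equilibrium with growth rate comparable to $\rho^j$. When it leaves equilibrium, it disturbs group $j-1$. A disturbance at arbitrarily high frequency therefore reaches a fixed frequency in a short time.

This picture goes back to Lorenz [7]; see [8, 11] for non-uniqueness in shell models. Our resonances generalize the example in [4, §2]. Embedding a resonant model in a dispersive equation follows the philosophy of [5], and we integrate by parts in time as in [1].

We use two outside results.

- Smooth solutions of (1) exist locally, depend continuously on the data, and persist while their $H^1$ norm is bounded (see [10, Theorem 1.1]).
- An absolutely irreducible plane curve of degree $d\ge2$ has $O_{d,\epsilon}(N^{1/d+\epsilon})$ integer points in a square of side $N$, uniformly in its coefficients (Bombieri–Pila [2]).

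Throughout, $\eta=10^{-2}$ and $\delta=10^{-4}$. The notation $O(j^{-\infty})$ means $O_B(j^{-B})$ for every $B$.

## 2. The frequencies

Fix a power of two $h\ge2$, and let $j_0$ be large. Given integer *digits* $d_j\in[j^3,2j^3)$ for $j\ge j_0$, put

$$Q_{2j}=3,\quad g_{2j}=h,\qquad Q_{2j+1}=91j^4+1,\quad g_{2j+1}=h(1+273d_j),$$

and $g_{2j_0-1}=h$. For odd $r>2j_0$ we have $18h<2g_r<Q_r$. Starting from a large integer $a_{2j_0}$, define for $r\ge2j_0$

$$a_{r+1}=Q_ra_r+\tfrac12g_r(Q_r^3+1),\qquad p_r=a_r+Q_r^2g_r,\qquad q_r=a_r-g_{r-1}.$$

We call $C_r=\{a_r,p_r,q_r\}$ a *cluster* and $C_{2j}\cup C_{2j+1}$ *level $j$*. *Link $r$* is the quadruple $(p_r,q_{r+1},-a_r,-a_{r+1})$. Since $a_{r+1}-g_r/2=Q_r(a_r+Q_r^2g_r/2)$, the identity

$$(X+\alpha)^3-X^3=3\alpha(X+\alpha/2)^2+\alpha^3/4\tag{2}$$

shows that the sum and the sum of cubes of link $r$ are

$$\ell_r=g_r(Q_r^2-1),\qquad \omega_r=g_r^3(Q_r^6-1)/4,$$

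whatever the value of $a_r$. Set

$$S=\bigcup_r\pm C_r,\qquad \Lambda=\{0\}\cup\{\pm\ell_r:r\ge2j_0\}\subset h\mathbb Z.$$

The numbers $N_r=a_{2j_0}\prod_{2j_0\le i<r}Q_i$ do not depend on the digits. They grow faster than any exponential, so $2^r=N_r^{o(1)}$. We take $a_{2j_0}$ so large that $N_r\ge r^{20}$ and $|\xi/N_r-1|\le1/100$ for all $\xi\in C_r$ and all digits.

A *quartet of size $N$* is a quadruple of integers $m_i$ with

$$\max|m_i|=N,\quad \min|m_i|\ge N^{1-\eta},\quad \Big|\sum m_i\Big|\le N^{2\eta},\quad \Big|\sum m_i^3\Big|\le N^{4\eta}.$$

It is *trivial* if it consists of two opposite pairs. All but finitely many links are quartets.

**Lemma 3.** *The digits can be chosen so that the following hold.*

**(a)** *$\operatorname{dist}(\ell,S)\ge\langle\ell\rangle^{1/2}$ for all $\ell\in\Lambda$.*

**(b)** *Up to order and overall sign, every sufficiently large quartet with at least two entries in $S$ is trivial, or is a link, or has the form $(\xi,-\xi',m,-n)$ with $\xi\ne\xi'$ in one cluster and $m,n\notin S$.*

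**(c)** *If $\xi\in S$ and $|\xi|$ is sufficiently large, there are no $\xi',\xi''\in S$ and integers $g\ne0$, $g'$ with $|\xi'|,|\xi''|\le|\xi|^{1-\eta/4}$, $|g|,|g'|\le|\xi|^{3\delta}$ and*

$$|\xi^3+(g-\xi)^3+\xi'^3+\xi''^3+(g'-\xi'-\xi'')^3|\le|\xi|.$$

*Proof.* Choose the digits independently and uniformly. We show that (a) has positive probability and that (b) and (c) hold almost surely.

Since $2a_{i+1}\equiv g_i\pmod{Q_i}$, the number $a_r$ determines all the digits used to construct it. Digit $d_j$ has $j^3\ge(3Q_{2j+1})^{2/3}$ values. Hence, for $r'\le r$ and any $a$,

$$\mathbb P(a_r=a\mid g_i,\ i<r')\lesssim(N_{r'}/N_r)^{2/3}.\tag{3}$$

*Proof of (a).* For $\ell=0$ and $\ell=\pm8h$ this is clear. For $r=2j+1$, the possible values of $\ell_r$ are $O(hj^{11})$ and are spaced more than $j^8$ apart. Only clusters of index less than $r$ can violate (a) at $\ell_r$. They are determined by earlier digits, and each of their at most $3r$ elements excludes at most one value of $d_j$. So (a) fails with probability at most $\sum_{j\ge j_0}9j^{-2}<1$.

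*Proof of (c).* We may assume $\xi\in C_r$. Condition on the digits needed to determine all clusters that can contain $|\xi'|$ or $|\xi''|$. There are then $N_r^{6\delta+o(1)}$ choices of $(\xi',\xi'',g,g',\xi-a_r)$. Each allows $O(1)$ values of $a_r$, because $\xi^3+(g-\xi)^3$ has derivative of size $\gtrsim N_r$. By (3), the failure probability is at most $N_r^{6\delta-\eta/6+o(1)}$. This is summable, and Borel–Cantelli applies.

*Proof of (b).* Suppose first that the quartet has entries $\xi_1$ and $s\xi_2$, where $\xi_1\in C_r$, $\xi_2\in C_{r'}$, $r'\ge r$, $s=\pm1$, and $(r',s)\ne(r,-1)$. With $X=a_r$, write

$$\xi_1=X+\theta_1,\qquad \xi_2=AX+B+\theta_2,\qquad\text{where } a_{r'}=Aa_r+B,\quad A=N_{r'}/N_r.$$

Here $B$ depends only on the $g_i$ with $i\ge r$, which are independent of $a_r$. Condition on them.

Let $\ell$ and $\omega$ be the sum and the sum of cubes of the quartet, and let $m$ be a third entry. Then $(X,m)$ lies on the curve

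$$\xi_1^3+s\xi_2^3+m^3+(\ell-\xi_1-s\xi_2-m)^3=\omega.$$

The equation is not identically satisfied, since $1+sA\ne0$. Put $\bar N=2N_r^{1/(1-\eta)}$, an upper bound for the size of the quartet. There are at most $\bar N^{6\eta+o(1)}$ choices of $(r',s,\theta_1,\theta_2,\ell,\omega)$. For each curve, Bombieri–Pila bounds by $\bar N^{1/2+o(1)}$ the number of relevant $X$ coming from components other than non-vertical rational lines. This leaves at most $N_r^{3/5}$ exceptional values of $X$. By (3) and Borel–Cantelli, almost surely $a_r$ is not exceptional for large $r$.

So $(X,m)$ lies on a non-vertical rational line contained in the curve. Along it, the four entries have slopes $1,sA,v,v'$ whose sum and sum of cubes vanish. This gives $(1+sA)(1+v)(1+v')=0$, so $\{v,v'\}=\{-1,-sA\}$. The other two entries are therefore $-(\xi_1+\alpha)$ and $-s(\xi_2+\beta)$ with constant integers $\alpha,\beta$. By (2),

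$$\alpha(\xi_1+\alpha/2)^2+s\beta(\xi_2+\beta/2)^2$$

is constant in $X$. Thus $\alpha=-sA^2\beta$. If $\beta=0$, the quartet is trivial. Otherwise

$$(1+sA^3)\beta=-\Delta,\qquad \Delta:=2(\xi_2-A\xi_1).\tag{4}$$

We go through the cases, with $r$ large.

*Case $r'=r$.* Then $\beta=\xi_1-\xi_2$ and the quartet is trivial.

*Case $r'=r+1$, $\xi_1\in\{a_r,p_r\}$, $\xi_2\in\{a_{r+1},q_{r+1}\}$.* Then $\Delta=g_r(\pm Q_r^3\pm1)$. Neither of $Q_r^3\pm1$ divides $2g_r$, so (4) forces $s$ to be the relative sign of $\xi_1,\xi_2$ in link $r$. Since (4) determines $\alpha$ and $\beta$, the quartet is that link.

*Case $r'=r+1$, with $\xi_1=q_r$ or $\xi_2=p_{r+1}$.* If $r$ is even, $\Delta/2$ is congruent modulo $91$ to one of $15h,16h,17h,18h,-12h$. So neither $26$ nor $28$ divides $\Delta$. If $r$ is odd, $\Delta$ is congruent modulo $Q_r^3+s$ to $\theta$ or $\theta\pm2g_r$, where $\theta\in\{18h,\,2hQ_r,\,2hQ_r+18h\}$. These numbers are nonzero and smaller than the modulus. Both alternatives contradict (4).

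*Case $r'\ge r+2$, with exactly one odd index in $[r,r')$.* Let $Q,g$ belong to that index. Let $i,i'\in\{0,1\}$ count the even indices before and after it, so that $i+i'\ge1$ and $A=3^{i+i'}Q$. Since $g\lesssim Q^{3/4}$, the recursion gives $\Delta=\pm3^{i'}gQ^3+o(Q^3)$. Hence

$$\Delta/(A^3+s)=\pm3^{-3i-2i'}g+o(1).$$

This is not an integer, because $3\nmid g$.

*Case of at least two odd indices in $[r,r')$.* Let $Q$ be the largest $Q_i$ in this range. Then $A\gtrsim Q^2$ and $|\Delta|\lesssim AQ^3=o(A^3)$, contradicting $\beta\ne0$.

Finally, suppose that even after a change of overall sign there is no pair $\xi_1,s\xi_2$ as above. Then exactly two entries lie in $S$, and they are $\xi,-\xi'$ with $\xi,\xi'$ in one cluster. If $\xi=\xi'$, the bound on the sum of cubes makes the quartet trivial. ∎

## 3. A cascade in a model system

Let $\varepsilon>0$ be small, $1<\rho<2$ and $\lambda_j=\rho^j$. Put $c=\varepsilon/3$ and $c'=3\varepsilon$, and define

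$$(c_r^-,c_r^+,\nu_r)=\begin{cases}(c,\ c',\ 1+c),&r\text{ even},\\[2pt] \big(\rho/(\ell_rQ_r),\ Q_r/(\rho\ell_r),\ 1+c'\big),&r\text{ odd},\end{cases}$$

with $c^+_{2j_0-1}=0$. For large $j_0$ we have $j^{-16}\le c^\pm_{2j+1}\le j^{-7}$.

The unknowns are complex amplitudes $b_\xi$ for $0<\xi\in S$. We write them as $\mathsf a_r,\mathsf p_r,\mathsf q_r$ for $\xi=a_r,p_r,q_r$. In level $j$ the model is $\dot b_\xi=i\lambda_j\mathcal N_\xi(b)$, where

$$\begin{aligned}
\mathcal N_{a_r}&=(|\mathsf a_r|^2-\nu_r)\mathsf a_r+c_r^-\mathsf p_r\mathsf q_{r+1}\bar{\mathsf a}_{r+1}+c_{r-1}^+\mathsf q_r\mathsf p_{r-1}\bar{\mathsf a}_{r-1},\\
\mathcal N_{p_r}&=(|\mathsf p_r|^2-\nu_r)\mathsf p_r+c_r^-\mathsf a_r\mathsf a_{r+1}\bar{\mathsf q}_{r+1},\\
\mathcal N_{q_r}&=(|\mathsf q_r|^2-\nu_r)\mathsf q_r+c_{r-1}^+\mathsf a_r\mathsf a_{r-1}\bar{\mathsf p}_{r-1}.
\end{aligned}\tag{5}$$

**Equilibrium.** If the odd links are deleted, the levels decouple. Each then has the equilibrium $b^*$ given by

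$$\mathsf a_{2j}=\mathsf p_{2j}=\mathsf a_{2j+1}=\mathsf q_{2j+1}=1,\qquad \mathsf q_{2j}=\sqrt{1+c},\qquad \mathsf p_{2j+1}=\sqrt{1+c'}.$$

On real amplitudes, the Jacobian of the decoupled $\mathcal N$ at $b^*$ is $2I+O(\varepsilon)$. For large $j_0$, the contraction principle in $\ell^\infty$ therefore gives a real zero $b^0$ of the full system (5), with $b^0-b^*=O(j^{-7})$ in level $j$.

**Linearization.** Let $L$ be the real-linear operator on $\mathbb C^6$ obtained by linearizing the decoupled field $i\mathcal N$ at $b^*$. Write the perturbations of $\mathsf a_{2j},\mathsf p_{2j},\mathsf a_{2j+1},\mathsf q_{2j+1}$ as $\alpha_m+i\phi_m$, $m=1,\dots,4$. Put $c_1=c_2=c$, $c_3=c_4=c'$ and

$$\Theta=\sum_m(-1)^m\phi_m,\qquad \Xi=2\sum_m(-1)^m(1-c_m)\alpha_m.$$

The linearized equations are

$$\dot\alpha_m=(-1)^mc_m\Theta,\qquad \dot\phi_m=2(1-c_m)\alpha_m+c_m\sum_l\alpha_l.$$

The other two modes decouple and satisfy $\dot\alpha=0$, $\dot\phi=2\nu_r\alpha$. Thus

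$$\dot\Theta=\Xi,\qquad \dot\Xi=\mu^2\Theta,\qquad \mu:=2\sqrt{c(1-c)+c'(1-c')}.$$

On the invariant subspace $\{\Theta=\Xi=0\}$ we have $L^2=0$. Let $\mathbf e$ be the eigenvector for $\mu$ with $\Theta=1$, and let $\chi=(\Xi+\mu\Theta)/(2\mu)$. Then

$$e^{\tau L}Z=e^{\mu\tau}\chi(Z)\mathbf e+O((1+\tau)|Z|),\qquad\tau\ge0.\tag{6}$$

The vector $\mathbf e$ has $\alpha_1=-c/\mu$ and $\phi_1=-2c(1-c)/\mu^2$, and it vanishes on the two decoupled modes.

**Coupling.** Let $Z_j\in\mathbb C^6$ be the level $j$ part of $b-b^0$. Level $j$ acts on level $j-1$ only through

$$F_j=\mathsf a_{2j}\bar{\mathsf q}_{2j}-\mathsf a^0_{2j}\mathsf q^0_{2j}.$$

The derivative of $F_j$ at $b^*$ in the direction $\mathbf e$ is $F_*=\sqrt{1+c}\,(\alpha_1+i\phi_1)$. Its real and imaginary parts are both negative.

To leading order, the force on level $j$ is $c^-_{2j+1}\mathcal MF_{j+1}$. Here $\mathcal MF\in\mathbb C^6$ has components $i\sqrt{1+c'}\,\bar F$ at $\mathsf a_{2j+1}$, $iF$ at $\mathsf p_{2j+1}$, and zero elsewhere. Its unstable coordinate is

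$$G(F):=\chi(\mathcal MF)=-\frac{\sqrt{1+c'}}{2\mu}\big(2(1-c')\operatorname{Im}F+\mu\operatorname{Re}F\big).$$

In particular $G(F_*)>0$. For $T>0$ put

$$\mathcal L_j[\varphi]=\lambda_{j-1}\int_0^Te^{-\mu\lambda_{j-1}t}\varphi(t)\,dt.$$

**Proposition 4.** *There is $\rho\in(1,2)$, depending only on $\varepsilon$, with the following property. Fix $T>0$. Suppose that for all large $J$ and $\vartheta=\pm1$ we have continuous amplitudes on $[0,T]$ such that:*

1. *$|b_\xi|\le3$ for all $\xi$;*
2. *$Z_j(0)=0$ for $j<J$, and $Z_J(0)=\vartheta\mathbf e/J$;*
3. *for large $j\le J$, for $\xi$ in a level $l\in[j/3,j]$, and for $0\le t\le j/\lambda_j$, uniformly in $J$,*

$$b_\xi(t)=b_\xi(0)+i\lambda_l\int_0^t\mathcal N_\xi(b)\,dt'+O(j^{-\infty}).$$

*Then there are $j_1$ and $c_*>0$ such that $\vartheta\,\mathcal L_{j_1}\big[\mathsf a^0_{2j_1}-|\mathsf a_{2j_1}|\big]\ge c_*$ for all large $J$.*

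*Proof.* Apart from those in $O(j^{-\infty})$, constants in this proof depend only on $\varepsilon$. We assume $j\ge j_1$, where $j_1$ may depend on everything except $J$. Put $K_0=2|F_*|/G(F_*)$ and $D=17/(\rho-1)$. We prove

$$\vartheta\mathcal L_j[G(F_j)]\ge\max\big(j^{-D},\,K_0^{-1}\mathcal L_j[|F_j|]\big)\tag{7}$$

by downward induction from $j=J$. So let either $j=J$, or $j<J$ with (7) known for $j+1$.

*The size of the disturbance.* Put $\zeta=1/J$ if $j=J$ and $\zeta=0$ otherwise. Write $c^-=c^-_{2j+1}$ and

$$\beta=\zeta+\vartheta c^-\mathcal L_{j+1}[G(F_{j+1})].$$

For $j=J$ the second term is $O(J^{-7})$. Hence in both cases

$$j^{-D-17}\le\beta\le2/j,\qquad \zeta+c^-\mathcal L_{j+1}[|F_{j+1}|]\le C\beta.\tag{8}$$

Use the time $\tau=\lambda_jt$ and put $Y=\beta e^{\mu\tau}$. While $Y\le1$, (8) gives $\tau\le j^{1/8}$, so hypothesis 3 applies.

*The linear phase.* Let $m(\tau)=\max_{j/2\le l\le j}|Z_l|$. The level just below this range has $Z_l=O(j^{-\infty})$, because $\lambda_lt\le j\rho^{-j/2}$. Taylor expansion of (5) gives, for $j/2\le l\le j$,

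$$\frac{dZ_l}{d\tau}=\rho^{l-j}LZ_l+\mathbf 1_{l=j}\,c^-\Big(\mathcal MF_{j+1}+O\big((m+j^{-1})|F_{j+1}|\big)\Big)+O(m^2+m/j).$$

This holds in integrated form, with an error $O(j^{-\infty})$. In Duhamel's formula that error contributes $O(j^{-\infty})e^{\mu\tau}\le Y/j$.

Define

$$Z^{\rm lin}=\vartheta\zeta e^{\mu\tau}\mathbf e+c^-\int_0^\tau e^{(\tau-\tau')L}\mathcal MF_{j+1}\,d\tau'.$$

By (6) and (8), $|Z^{\rm lin}|\le C_0Y$. By (6) and the boundedness of $F_{j+1}$,

$$Z^{\rm lin}=\vartheta Y\mathbf e+O(j^{-7}(1+\tau)^2).$$

As long as $m\le2C_0Y$ and $Y\le1$, Duhamel's formula and (8) give

$$|Z_l-\mathbf 1_{l=j}Z^{\rm lin}|\le C\big(Y^2+j^{-1}(1+\tau)Y\big).$$

By continuity, this holds until $Y$ reaches a small constant $Y_0=Y_0(\varepsilon)$. Consequently

$$Z_j=\vartheta Y\mathbf e+O\big(Y^2+\min(Y,j^{-1/2})\big)\qquad\text{for }Y\le Y_0.\tag{9}$$

*Transmission.* Let $\varphi$ be one of $\vartheta G(F_j)$, $|F_j|$ and $\vartheta(\mathsf a^0_{2j}-|\mathsf a_{2j}|)$. Let $k_\varphi>0$ be $G(F_*)$, $|F_*|$ and $c/\mu$, respectively. For $Y\le Y_0$, $\varphi$ equals $k_\varphi Y$ up to the error in (9). At later times $\varphi=O(1)$, by hypothesis 1. Changing variables from $t$ to $Y$,

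$$\mathcal L_j[\varphi]=\frac{\beta^{1/\rho}}{\mu\rho}\int Y^{-1-1/\rho}\varphi\,dY=\frac{\beta^{1/\rho}}{\mu}\Big(\frac{k_\varphi}{\rho-1}+O(1)\Big).\tag{10}$$

Indeed,

$$\int_\beta^{Y_0}Y^{-1/\rho}\,dY=\frac{\rho}{\rho-1}+O(|\log Y_0|)+o(1)\qquad(j\to\infty).$$

The error $\min(Y,j^{-1/2})$ contributes $o(1)$, by dominated convergence. The error $Y^2$ and the range $Y>Y_0$ contribute $O(1)$, uniformly in $\rho$.

Now fix $\rho$ so close to $1$ that the main terms in (10) dominate. Then $\mathcal L_j[\varphi]\ge\beta^{1/\rho}\ge j^{-D}$ for all three functions, and $\mathcal L_j[|F_j|]\le K_0\vartheta\mathcal L_j[G(F_j)]$. This proves (7). The third function at $j=j_1$ gives the proposition. ∎

## 4. The initial data

Let $U$ be a real trigonometric polynomial such that

$$2\kappa:=\widehat{f'''(U)}(0)\ne0,\qquad \kappa':=\widehat{f''''(U)}(0)\ne0.$$

Since $k\ge4$, these conditions can be achieved by adding an arbitrarily small constant to any trigonometric polynomial. So such $U$ are dense.

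Choose $h>k\deg U$. Then choose, in this order: $\varepsilon$ small, $\rho$ from Proposition 4, $j_0$ large, $a_{2j_0}$ large, and digits from Lemma 3. Writing $j(\xi)$ for the level of $|\xi|$, put

$$w=\sum_{\xi\in S}\Big(\frac{\lambda_{j(\xi)}}{|\kappa\xi|}\Big)^{1/2}b^0_{|\xi|}\,e^{i\xi x}.$$

For every $s<1/2$, the norm $\|w\|_{A^s}$ is finite and tends to zero as $a_{2j_0}\to\infty$. Put $\varepsilon_r=\varepsilon$ for even $r$ and $\varepsilon_r=1/\ell_r$ for odd $r$.

**Lemma 5.** *There is a real $\psi$ with spectrum in $\Lambda$ and $\|\psi\|_{A^{3/5}}\lesssim_{U,h}\varepsilon+j_0^{-1}+\|w\|_{A^{2/5}}$ such that $u_0=U+w+\psi$ satisfies*

$$\widehat{f'''(u_0)}(0)=2\kappa,\qquad \widehat{f'''(u_0)}(\pm\ell_r)=-\kappa\varepsilon_r\quad\text{for all }r.\tag{11}$$

*Proof.* Let $P_\Lambda$ be the Fourier projection to $\Lambda$. We claim that

$$\|P_\Lambda(w^pz_1\cdots z_q)\|_{A^{3/5}}\lesssim\|w\|_{A^{2/5}}^p\prod_i\|z_i\|_{A^{3/5}}.$$

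Consider an output frequency $\ell\in\Lambda$, and let $n_1$ be the largest input frequency. If $n_1$ belongs to some $z_i$, use $\langle\ell\rangle\lesssim\langle n_1\rangle$. If it belongs to $w$, Lemma 3(a) gives another input with $\langle n_2\rangle\gtrsim\langle\ell\rangle^{1/2}$. Then $\langle\ell\rangle^{3/5}\lesssim\langle n_1\rangle^{2/5}\langle n_2\rangle^{2/5}$. This proves the claim.

Since $\Lambda\subset h\mathbb Z$ and $h>k\deg U$,

$$P_\Lambda f'''(U+w+\psi)=2\kappa+\kappa'\psi+\mathcal Q(w,\psi),$$

where every term of $\mathcal Q$ contains $w$ or is at least quadratic in $\psi$. The nonconstant part of the target (11) has $A^{3/5}$ norm $O(\varepsilon+j_0^{-1})$. The contraction principle gives $\psi$. ∎

Let $\mathcal W$ be the set of all $u_0$ obtained in this way. It is dense in $A^s$, and hence in $H^s$, for every $s<1/2$. From now on $u_0\in\mathcal W$ is fixed, and constants may depend on it.

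## 5. Reduction of the equation to the model

For a smooth solution $u$ we make the usual gauge transformation (see [4]):

$$v(t,x)=u\Big(t,\,x+\int_0^t\widehat{f'(u)}(t',0)\,dt'\Big)=\sum_n\langle n\rangle^{-1/2}y_n(t)\,e^{i(nx+n^3t)}.$$

Then $y_{-n}=\bar y_n$, and

$$\dot y_n=\sum_{p\le k}\ \sum_{n_1+\dots+n_p=n}K\,e^{i\Omega t}\,y_{n_1}\cdots y_{n_p},\tag{12}$$

where

$$\Omega=\sum_in_i^3-n^3,\qquad K=-if_p\,n\langle n\rangle^{1/2}\big(1-\#\{i:n_i=n\}\big)\prod_i\langle n_i\rangle^{-1/2}.$$

Put $\gamma_\ell(t)=\widehat{f'''(v)}(t,\ell)$ and $z=\mathbf 1_{\mathbb Z\setminus S}\,y$. For $\xi\in C_r$ in level $j$, define $b_\xi$ by

$$y_\xi=(\lambda_j/|\kappa|)^{1/2}e^{i\nu_r\lambda_jt}\,b_\xi,\tag{13}$$

with $\bar y_\xi$ on the left if $\kappa<0$. For a sequence of functions on $[0,T]$, $T\le1$, let $\|F\|_\alpha=\sum_n\langle n\rangle^\alpha\sup_t|F_n(t)|$. Fix exponents

$$\sigma=\delta/2<\sigma_1<\sigma_2<\sigma_3=\sigma(1+\eta/3).$$

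Throughout this section we assume

$$|b_\xi|\le3\ \text{ on }[0,T]\text{ for all }\xi,\qquad \|z\|_\sigma\le M.\tag{14}$$

Constants may depend on $M$, but not on $T$ or on the solution.

Write $F\in\mathcal R^\alpha$ if $\|F\|_{\alpha'}\lesssim_{\alpha'}1$ for all $\alpha'<\alpha$. By (14), $y\in\mathcal R^0$ and $z\in\mathcal R^\sigma$. Call $E$ *negligible* if $E\in\mathcal R^{-1}$ and $\int_0^tE\,dt'\in\mathcal R^{\sigma_3}$.

For $0<\xi\in S$, let $\mathcal T_\xi$ be $\frac i2\gamma_0|y_\xi|^2y_\xi$ plus the following link terms. For link $r$, write $(a,p,a',q)=(a_r,p_r,a_{r+1},q_{r+1})$ and $\Gamma=(apa'q)^{-1/2}\gamma_{-\ell_r}e^{i\omega_rt}$. Its contributions to $\mathcal T_a,\mathcal T_p,\mathcal T_{a'},\mathcal T_q$ are, respectively,

$$-ia^2\Gamma y_py_q\bar y_{a'},\quad -ip^2\bar\Gamma y_ay_{a'}\bar y_q,\quad -ia'^2\Gamma y_py_q\bar y_a,\quad -iq^2\bar\Gamma y_ay_{a'}\bar y_p.$$

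These terms satisfy a conservation law in each cluster:

$$\operatorname{Re}\sum_{\xi\in C_r}\xi^{-2}\,\bar y_\xi\mathcal T_\xi=0.\tag{15}$$

**Proposition 6.** *Under (14),*

$$\dot y_\xi=\mathcal T_\xi+D_\xi y_\xi+E_\xi\qquad(0<\xi\in S),\tag{16}$$

$$\dot z_n=i\sum_{m\notin S}\frac nmH_{nm}z_m+D_nz_n+E_n\qquad(n\notin S).\tag{17}$$

*Here $E$ is negligible and $|D_n(t)|\lesssim1$. The matrix $H(t)$ is Hermitian and is supported where $|n|$ is large and $|n-m|\le|n|^{1/2}$. For every $\epsilon>0$,*

$$\sum_{n,m}|n|^{-\epsilon}\sup_t|H_{nm}|\lesssim_\epsilon1.\tag{18}$$

*Proof.* In a multilinear sum such as (12), let $N$ be the largest modulus of the input and output frequencies. We repeatedly use the following consequence of Young's inequality.

> If the inputs are in $\mathcal R^0$ and the kernel is $O\big(\langle n\rangle^{-\alpha}(\langle n\rangle/N)^\theta\big)$ for some $\theta>0$, then the output is in $\mathcal R^\alpha$.

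In particular, a kernel $O(N^{-\alpha})$ with $\alpha>0$ gives an output in $\mathcal R^\alpha$. Tuples with bounded $N$ contribute negligibly, so we assume $N$ large whenever needed.

**Step 1: kernel bounds.** Consider a tuple in (12) with $K\ne0$. List $-n,n_1,\dots,n_p$ in order of decreasing modulus as $m_0,m_1,\dots$, padded with zeros. Put $g=m_0+m_1$ and $P=\prod_{i\ge2}\langle m_i\rangle$. Then $|m_1|\ge N/k$ and

$$|K|\lesssim n^2N^{-1}P^{-1/2}.\tag{19}$$

Call the tuple *fast* if $|\Omega|\ge N^2/k$, and *slow* otherwise. Slow tuples satisfy

$$|g|N^2\lesssim|m_2m_3|\max(|g|,|m_4|)\quad\text{if }g\ne0,\qquad\quad |m_3|\gtrsim|m_2|\ge|n|\quad\text{if }g=0.\tag{20}$$

For the first bound, write $\Omega=-3gm_0m_1+(g^3+\sum_{i\ge2}m_i^3)$. The numbers $g,m_2,m_3,\dots$ have sum zero. The sum of cubes of such numbers is at most a constant times the product of the three largest moduli, as one sees by factoring the sum of the two largest cubes.

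For the second bound, if $g=0$ and $|m_2|<|n|$, then exactly one input equals $n$, so $K=0$. Also, $\sum_{i\ge2}m_i=0$ gives $|m_3|\gtrsim|m_2|$.

In both cases $P\gtrsim n^2$. So slow tuples have $|K|\lesssim|n|/N$.

**Step 2: regularity in time.** By (19), $\dot y\in\mathcal R^{-1}$. Write the fast part of (12) as $\dot B-B'$, where

$$B_n=\sum_{\rm fast}\frac K{i\Omega}e^{i\Omega t}\prod_iy_{n_i},\qquad B'_n=\sum_{\rm fast}\frac K{i\Omega}e^{i\Omega t}\frac d{dt}\prod_iy_{n_i}.$$

Since $|K/\Omega|\lesssim n^2/N^3$, we have $B\in\mathcal R^1$ and $B'\in\mathcal R^0$. It follows that $\dot B\in\mathcal R^{-1}$ and $\dot y-\dot B\in\mathcal R^0$. The $C^{1/2}$ seminorm of $B_n$ is at most $\langle n\rangle\sup|B_n|+\langle n\rangle^{-1}\sup|\dot B_n|$. Therefore

$$\big(\|y_n\|_{C^{1/2}[0,T]}\big)_n\in\mathcal R^0.$$

Splitting an integral into periods gives $|\int_0^te^{i\Omega t'}F\,dt'|\lesssim|\Omega|^{-1/2}\|F\|_{C^{1/2}}$. Since $\delta>\sigma_3$, we obtain the following rule.

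> $(*)$ In a multilinear sum in $y$ with phases $e^{i\Omega t}$ and a time-independent kernel $O((\langle n\rangle/N)^{1/2})$, any set of tuples, each having $|\Omega|\ge N^{2\delta}$ or kernel $O(N^{-\delta})$, contributes negligibly.

**Step 3: fast tuples.** The term $\dot B$ is negligible. Substitute (12) into $B'$. The result is a multilinear sum in $y$, whose phase is again the sum of the cubes of the inputs minus $n^3$.

Let $m$ be the differentiated frequency and $N'$ the size of the original tuple. The new kernel is bounded by a constant times

$$|n|^{3/2}|m|N'^{-2}\prod_i\langle n_i\rangle^{-1/2}\le|n|^{1/2}\prod_i\langle n_i\rangle^{-1/2},$$

where the product runs over the inputs of the new sum.

If two inputs have modulus at least $N^{1/10}$, the kernel is $O(N^{-1/20})$. If only one does and it differs from $n$, the phase is $\gtrsim N^2$. Both cases are negligible by $(*)$. In the remaining terms the large input equals $n$. They sum to $D_ny_n$ with $|D_n|\lesssim1$, because $\|y\|_{-1/2}\lesssim1$.

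**Step 4: slow tuples.** Call a slow tuple *critical* if $|K|\ge N^{-\delta}$ and $|\Omega|\le N^{2\delta}$. By $(*)$, any set of non-critical slow tuples is negligible. By (19), critical tuples satisfy

$$|n|\gtrsim N^{1-\delta},\qquad P\lesssim N^{2+2\delta}.\tag{21}$$

Call a tuple a *quartet tuple* if three of its inputs form a quartet with $-n$ and its other inputs have modulus at most $N^\eta$. All large quartet tuples are slow.

Observe that $|g|<|m_4|$ implies $|m_2|\sim|m_3|$. Hence, by (20) and (21), a critical tuple with $|m_4|\le N^\eta$ has $|m_3|\gtrsim N^{1-\eta/2}$. It is therefore a quartet tuple.

Now consider a critical tuple with $|m_4|>N^\eta$. By (21), $|m_2m_3|\lesssim N^{2+2\delta-\eta}$. So (20) forces $0<|g|<|m_4|$ and $|m_2m_3m_4|\gtrsim|g|N^2$. Consequently

$$|g|+|m_5|\lesssim N^{2\delta},\qquad |m_2|\le N^{1-\eta/3},\qquad |m_3m_4|\gtrsim N^{1+\eta/3}.$$

In particular $-n\in\{m_0,m_1\}$ and $|m_2+m_3+m_4|\lesssim N^{2\delta}$.

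The numbers $m_2,m_3,m_4$ cannot all lie in $S$. Indeed, $a_{r+1}\ge3a_r$, so a signed sum of three of the $a_r$ has modulus at least one third of the smallest. This would give $|m_2+m_3+m_4|\ge N^\eta/3-N^{o(1)}$.

By Lemma 3(c), it is also impossible that two of $m_2,m_3,m_4$ and the largest input all lie in $S$. Thus at least two of the four largest inputs are outside $S$. Using $z\in\mathcal R^\sigma$ for these two inputs gains a factor $|m_3m_4|^{-\sigma}\lesssim N^{-\sigma_3}$. So these tuples are negligible.

Modulo negligible terms, the slow part of (12) is therefore the sum over all quartet tuples.

**Step 5: quartet tuples.** If two of the three large inputs lie outside $S$, we gain $N^{-2\sigma(1-\eta)}$, and the contribution is negligible. Otherwise Lemma 3(b) applies.

Fix the three large inputs, and sum over their positions, over the small inputs and over $p$. When the large inputs are distinct, this produces the coefficient $\gamma^N_\ell$. It is defined like $\gamma_\ell$, with $v$ truncated to frequencies at most $N^\eta$, and $\ell$ is $n$ minus the sum of the large inputs. Since $y\in\mathcal R^0$,

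$$|\gamma_\ell^N-\gamma_\ell|\lesssim N^{-\eta/3},\qquad \sum_\ell\sup_{t,N}|\gamma^N_\ell|\lesssim1.\tag{22}$$

A trivial quartet has $K=0$ unless its inputs are $(n,n,-n)$. For $n=\xi>0$ these give $\frac i2\gamma_0^N|y_\xi|^2y_\xi$. The links give the link terms of $\mathcal T$, with $\gamma^N$ in place of $\gamma$. Replacing $\gamma^N$ by $\gamma$ costs $\xi^{-\eta/3+o(1)}$ at $\xi\in S$, which is negligible. This proves (16).

The third type in Lemma 3(b) gives the sum in (17), with

$$H_{nm}=-\operatorname{sgn}(n)\sum_{\xi,\xi'}\Big(\frac{nm}{\xi\xi'}\Big)^{1/2}\gamma^N_{n-m-\xi+\xi'}\,e^{i(\xi^3-\xi'^3+m^3-n^3)t}\,y_\xi\bar y_{\xi'}.$$

The sum is over distinct $\xi,\xi'$ in one cluster for which $(\xi,-\xi',m,-n)$ is a quartet of large size $N$. Exchanging $(n,\xi)$ with $(m,\xi')$ shows that $H$ is Hermitian. The support property follows from the definition of a quartet.

To prove (18), fix $\xi,\xi'$. We have $n\ne m$ and $n^3-m^3=\xi^3-\xi'^3+O(N^{4\eta})$. By (2), each value of $n-m$ allows $O(1)$ values of $n$, and $\xi^{1-\eta}\le|n|\le\xi^{1+o(1)}$. By (22), the pair $\xi,\xi'$ contributes at most $\xi^{-\epsilon(1-\eta)+o(1)}$ to (18). This is summable over the clusters. ∎

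## 6. Proof of Theorem 1

For large $J$ and $\vartheta\in[-1,1]$, define a real trigonometric polynomial $u_0^{J,\vartheta}$ as follows. Delete from $u_0$ all frequencies of modulus above $2N_{2J+1}$. Then, in the variables (13), change the level $J$ amplitudes from $b^0$ to $b^0+\vartheta\mathbf e/J$. Uniformly in $\vartheta$,

$$u_0^{J,\vartheta}\to u_0\ \text{ in }A^s\text{ for all }s<1/2,\qquad \|u_0^{J,\vartheta}-u_0\|_{A^0}=O(J^{-\infty}).\tag{23}$$

Let $u^{J,\vartheta}$ be the corresponding smooth solution.

### Uniform bounds

Put $M=3(\|U\|_{A^{3/5}}+\|\psi\|_{A^{3/5}})$. The spectra of $U$ and $\psi$ avoid $S$. Hence initially

$$|b_\xi(0)|\le1.1,\qquad \sum_n\langle n\rangle^{1/10}|z_n(0)|\le M/3.$$

Assume (14) on $[0,T]$. We show that both bounds improve if $T\le T_0$, where $T_0>0$ is independent of $J$ and $\vartheta$.

Let $R=\int_0^tE\,dt'$. Interpolating between $\|R\|_{-2}\lesssim T$ and $R\in\mathcal R^{\sigma_3}$ gives, for some $\theta\in(0,1)$,

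$$\|R\|_{\sigma_2}\lesssim T^\theta.\tag{24}$$

For $n\notin S$ put $\zeta_n=\langle n\rangle^{\sigma_1}(z_n-R_n)$. By (17), (18) and (24),

$$\dot\zeta_n=i\sum_m(n/m)^{1+\sigma_1}H_{nm}\zeta_m+D_n\zeta_n+O_{\ell^1}(1).$$

On the support of $H$ we have $(n/m)^{1+\sigma_1}=1+O(|n|^{-1/2})$. By (18), the matrix in this equation differs from the skew-Hermitian matrix $iH$ by an operator of norm $O(1)$ on $\ell^2$. Gronwall's inequality gives $\|\zeta(t)\|_{\ell^2}\lesssim1$, and so $|z_m|\lesssim\langle m\rangle^{-\sigma_1}$.

Insert this bound into (17), integrate in time, and use (18) with $\epsilon=\sigma_1-\sigma$. For small $T$ we get

$$\|z\|_\sigma\le M/3+CT^\theta\le M/2.$$

For a cluster $C_r$ in level $j$, put

$$\mathcal E_r=\sum_{\xi\in C_r}(N_r/\xi)^2|y_\xi-R_\xi|^2.$$

We have $|R_\xi\mathcal T_\xi|\lesssim\xi^{-\sigma_2+o(1)}\lesssim1$. So (15) and (16) give $|\dot{\mathcal E}_r|\lesssim\lambda_j$. Since $\mathcal E_r(0)\le3.8\lambda_j/|\kappa|$, we get $|b_\xi|\le5/2$ for small $T$.

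By continuity, (14) holds up to time $T_0$ as long as the smooth solution exists. It bounds $\|u\|_{L^\infty}$, and conservation of energy then bounds $\|u\|_{H^1}$ for each fixed $J$. Hence all the solutions exist on $[0,T_0]$, and

$$\sum_n\langle n\rangle^s\sup_{t\le T_0}|\hat u^{J,\vartheta}(t,n)|\le C_s\qquad(s<1/2).\tag{25}$$

### The cascade

Fix $T\in(0,T_0]$. Hypotheses 1 and 2 of Proposition 4 hold for $\vartheta=\pm1$. We check hypothesis 3.

The equation gives $|\partial_t\hat v(n)|\lesssim\langle n\rangle^3$. With (25), this gives $\|v(t)-v(0)\|_{A^0}\lesssim t^{\theta'}$ for some $\theta'>0$. Let $j\le J$ and $t\le j/\lambda_j$, so that $t=O(j^{-\infty})$. By (11) and (23), for every link meeting a level in $[j/3,j]$,

$$\gamma_0(t)=2\kappa+O(j^{-\infty}),\qquad \gamma_{-\ell_r}(t)e^{i\omega_rt}=-\kappa\varepsilon_r+O(j^{-\infty}).$$

Here we used that $\omega_r$ is bounded by a power of $j$.

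Up to $O(j^{-\infty})$, the factor $\xi^2(apa'q)^{-1/2}$ equals $1/Q_r$ for $\xi\in\{a,p\}$ and equals $Q_r$ for $\xi\in\{a',q\}$. Also $R_\xi=O(j^{-\infty})$ by (24), and $\int_0^t|D_\xi|\,dt'=O(j^{-\infty})$.

Substitute (13) into (16). The rotating factors cancel, because each link has two modes in each of its two clusters, with opposite signs. The resulting coefficients are exactly those of (5). Since $\lambda_lt\le j$, all errors remain $O(j^{-\infty})$ after integration. This is hypothesis 3.

Define

$$\Phi(u)=\mathcal L_{j_1}\big[\mathsf a^0_{2j_1}-|\mathsf a_{2j_1}|\big].$$

This functional depends only on the function $t\mapsto|\hat u(t,a_{2j_1})|$, and it is continuous under uniform convergence. Proposition 4 gives, for all large $J$,

$$\Phi(u^{J,1})\ge c_*,\qquad \Phi(u^{J,-1})\le-c_*.$$

### Passing to the limit

Let $\phi\in[-c_*,c_*]$. By continuous dependence for smooth solutions and the intermediate value theorem, there is $\vartheta_J\in[-1,1]$ with $\Phi(u^{J,\vartheta_J})=\phi$.

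Each Fourier coefficient of these solutions is Lipschitz in time, uniformly in $J$. By (25) and Arzelà–Ascoli, a subsequence converges in $C([0,T];A^s)$ for every $s<1/2$. The convergence is in particular uniform on $[0,T]\times\mathbb T$, so the limit $u_\phi$ solves (1) in the sense of distributions. By (23), $u_\phi(0)=u_0$.

Finally, $\Phi(u_\phi)=\phi$. So the functions $t\mapsto|\hat u_\phi(t,a_{2j_1})|$, $\phi\in[-c_*,c_*]$, are pairwise distinct. ∎
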